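# Borel Anosov representations of Fuchsian lattices: when are they all Hitchin?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee and Zhang proved that a cusped Borel Anosov representation of a lattice $\Gamma<\mathrm{PGL}_2(\mathbb R)$ into $\mathrm{PGL}_d(\mathbb R)$ is Hitchin if its image contains a unipotent element with one Jordan block. We determine when this hypothesis can be deleted. The main result is that it can always be deleted for $d=4$: every Borel Anosov representation of a closed surface group into $\mathrm{PGL}_4(\mathbb R)$ is Hitchin. For non-uniform lattices it can be deleted in every even dimension. For closed surfaces we construct non-Hitchin examples in every even dimension $d\ge6$.

## 1. Introduction

Let $\Gamma<\mathrm{PGL}_2(\mathbb R)$ be discrete with limit set $S^1=\partial\mathbb H^2$. A representation $\rho:\Gamma\to\mathrm{PGL}_d(\mathbb R)$ is *Borel transverse* if there is a continuous equivariant map $\xi=(\xi^1,\dots,\xi^{d-1})$ from $S^1$ to complete flags with two properties:

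- distinct points have transverse images;
- if $\gamma_no\to x$ and $\gamma_n^{-1}o\to y$ for some $o\in\mathbb H^2$, then $\rho(\gamma_n)F\to\xi(x)$ for every flag $F$ transverse to $\xi(y)$.

For lattices this is the same as being (cusped) Borel Anosov [CZZ]. The representation is *Hitchin* if $\xi$ is positive in the sense of Fock and Goncharov [FG].

### Previous results

- Lee and Zhang [LZ, Theorem 1.4] proved that a Borel transverse $\rho$ is Hitchin if its image contains a unipotent element with a single Jordan block.
- For closed surfaces and $d=4$, Canary and Tsouvalas [CT] proved that Borel Anosov representations are irreducible, and suggested that they might all be Hitchin. Davalo [D] proved this for maximal representations into $\mathrm{Sp}_4(\mathbb R)$.
- For odd $d$, Barbot's construction gives non-Hitchin examples ([Ba], [LZ, Appendix B]).
- Yao and Zhang [YZ] recently found the first non-Hitchin closed surface examples in even dimension. They cover the even $d$ divisible by $6$.

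### New results

**Theorem A.** *Every Borel Anosov representation of a uniform lattice $\Gamma<\mathrm{PGL}_2(\mathbb R)$ into $\mathrm{PGL}_4(\mathbb R)$ is Hitchin.*

The next theorem is much easier. It contains the theorem of Lee and Zhang.

**Theorem B.** *Let $\Gamma$ have limit set $S^1$ and contain a parabolic element, and let $\rho$ be Borel transverse. Let $\nu$ be the number of non-orientable bundles among the $d$ line bundles $\xi^i/\xi^{i-1}$ over $S^1$. Then the unipotent part of the image of every parabolic element has Jordan type $(\nu,d-\nu)$, and $\rho$ is Hitchin if and only if $\nu\in\{0,d\}$. If $d$ is even, $\rho$ is always Hitchin.*

**Theorem C.** *For every even $d\ge6$, every closed orientable hyperbolic surface group has a non-Hitchin Borel Anosov representation into $\mathrm{SL}_d(\mathbb R)$. For $d\ge8$ it can be taken reducible.*

With Barbot's examples and the trivial case $d=2$, this gives a complete answer.

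**Corollary.** *Let $\Gamma<\mathrm{PSL}_2(\mathbb R)$ be a torsion-free lattice and $d\ge2$. All (cusped) Borel Anosov representations $\Gamma\to\mathrm{PGL}_d(\mathbb R)$ are Hitchin if and only if $d\in\{2,4\}$, or $d$ is even and $\Gamma$ is non-uniform.*

### Results used

**(F1)** Positive triples form a $\mathrm{PGL}_d(\mathbb R)$-invariant union of components of the space of pairwise transverse triples. It contains the triples of osculating flags of the rational normal curve. A continuous transverse circle of flags containing one positive triple is positive ([FG], [GLW], [LZ, Theorem 2.2 and Proposition 1.7]).

**(F2)** Borel Anosov representations of closed surface groups into $\mathrm{SL}_4(\mathbb R)$ are irreducible [CT, Proposition 7.2].

**(F3)** A closed surface group representation is Borel Anosov if and only if its flat bundle over the geodesic flow has a dominated splitting into lines. Over the geodesic from $y$ to $x$ these lines are $\xi^i(x)\cap\xi^{d+1-i}(y)$, in order from most to least contracted ([L], [BPS]).

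### Method

A non-positive transverse circle of flags in $\mathbb R^4$ has one of two topological types (§4). For each type we construct an invariant disc of supporting planes (§5) or supporting lines (§6). Such a disc is bent along a geodesic lamination. The Anosov property forces the terms of a certain sum along the lamination to have one sign, but the sum telescopes to zero (§3).

The use of bending laminations goes back to Thurston and Mess. The construction in §6 adapts Brehm's proof of Kirszbraun's theorem [Br] and the max–min step in the Stone–Weierstrass theorem. Theorem C builds on the deformation of Bronstein and Davalo [BD] and on the positivity of its second variation, found in [YZ].

## 2. Proof of Theorem B

Let $\gamma$ be parabolic with fixed point $x$, and let $g$ be a lift of $\rho(\gamma)$ with $|\det g|=1$. For generic flags $G$ we have $g^nG\to\xi(x)$ as $n\to\pm\infty$. So $\xi^1(x)$ lies both in the sum of the generalized eigenspaces of largest modulus and in that of smallest modulus. Hence all eigenvalues have modulus one. Also the ratios of consecutive singular values of $g^n$ tend to infinity [LZ, Proposition B.1].

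Write $g=su$ for the Jordan decomposition. Then $u=\tau\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ for a representation $\tau$ of $\mathrm{SL}_2(\mathbb R)$ with integer weights $w_1\ge\dots\ge w_d$. The singular values of $g^n$ are comparable to $n^{w_i}$, so the weights are distinct. Thus $u$ has at most one Jordan block of odd size and at most one of even size. (A similar count appears in [KOP].) A non-real eigenvalue of $s$ would give two blocks of equal size, so $s^2=1$.

Let $F^\pm$ be the two opposite weight flags, with $F^+$ fixed by $u$. They lie on a $\tau$-equivariant transverse circle $\xi_\tau$. Put $\delta_n=\tau(\mathrm{diag}(n^{1/2},n^{-1/2}))$. A flag transverse to $F^+$ has the form $G=vF^-$ with $v$ unipotent and fixing $F^+$. Since $\delta_n^{-1}v\delta_n\to1$ and $\delta_n^{-1}u^n\delta_n=u$,
$$\delta_n^{-1}(F^+,u^nG,G)\longrightarrow(F^+,uF^-,F^-).$$
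In particular $u^nG\to F^+$, so $\xi(x)=F^+$. Taking $G=\xi(y)$ and $n$ even, we see that translates of triples of $\xi$ converge to a triple of $\xi_\tau$.

On any transverse circle, choose continuous generators of $\Lambda^i\xi^i(t)$ and $\Lambda^{d-i}\xi^{d-i}(t)$ for $t\in\mathbb R$. Let $\omega(s,t)$ be the wedge of the first at $s$ with the second at $t$, normalized to be positive for $s<t<s+2\pi$. For such $s,t$, we have $\omega(t,s)>0$ if and only if $\xi^i$ is orientable. So orientability of $\xi^i$ is detected by the sign of the projective invariant
$$\frac{\omega(t_1,t_2)\,\omega(t_2,t_3)\,\omega(t_3,t_1)}{\omega(t_2,t_1)\,\omega(t_3,t_2)\,\omega(t_1,t_3)}.$$
These signs agree for $\xi$ and $\xi_\tau$. The $i$-th line bundle of $\xi_\tau$ is non-orientable exactly when $w_i$ is odd. Hence $\nu$ is the size of the even block, or $0$ if there is none.

If $\nu\in\{0,d\}$, then $\tau$ is irreducible and (F1) shows that $\xi$ is positive. Conversely, Hitchin representations send parabolics to unipotents with one block [LZ, Theorem 2.4]. If $d$ is even there is no odd block, so $\nu=d$. ∎

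## 3. An obstruction carried by laminations

In §§3–6, $\rho$ is as in Theorem A. Passing to a finite-index subgroup does not change $\xi$, and we do so freely. Thus we assume that $S=\Gamma\backslash\mathbb H^2$ is a closed orientable surface and that $\rho$ takes values in $\mathrm{SL}(V)$, $V=\mathbb R^4$. (The obstruction to lifting vanishes on a double cover.)

A *ray* is a nonzero vector up to positive scaling. The segment $[\phi,\phi']$ consists of the nonnegative combinations of two rays. Orient $S^1$, and write $(x,y)$ for the open positive arc from $x$ to $y$.

Let $W$ be a finite-dimensional representation of $\Gamma$. A **contact disc** consists of:

- an invariant closed topological disc $\overline{\mathcal D}$ of rays in $W^*$, with interior $\mathcal D$;
- an equivariant homeomorphism $t\mapsto\phi_t$ from $S^1$ onto its boundary;
- a continuous equivariant family of rays $w_t$ in $W$, with $\phi(w_t)\ge0$ for all $\phi\in\overline{\mathcal D}$ and $t\in S^1$.

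Call $t$ a *contact* of $\phi$ if $\phi(w_t)=0$. We require that every $\phi$ has a contact, that $t$ is the only contact of $\phi_t$, and that $[\phi,\phi_t)\subset\mathcal D$ whenever $t$ is a contact of $\phi\in\mathcal D$.

Interior points of such a segment have $t$ as their only contact. If $\phi$ has distinct contacts $x,y$, the *crosscut* $[\phi_x,\phi]\cup[\phi,\phi_y]$ cuts $\mathcal D$ into two components. We say that the points of the component adjacent to $(x,y)$ lie *ahead of* $(\phi;x,y)$.

Suppose that $\phi'\ne\phi$ also has at least two contacts. If $t\neq x,y$ is one of them, then $[\phi',\phi_t]$ misses the crosscut. Therefore:

**(∗)** $\phi'$ cannot have contacts in both $(x,y)$ and $(y,x)$. If it has one in $(x,y)$, it lies ahead of $(\phi;x,y)$.

A **test family** assigns a line $e(g,m)\subset W$, continuously and equivariantly, to each unoriented geodesic $g$ and point $m\in g$. We require that $\phi$ does not vanish on $e(g,m)$ when both ends of $g$ are contacts of $\phi$. Put
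$$\beta(\phi,\phi';e,e')=\log\left|\frac{\phi'(e')\,\phi(e)}{\phi(e')\,\phi'(e)}\right|.$$
The test family is **monotone** if $\beta(\phi_n,\phi_n';e_n,e_n')$ is eventually nonzero, always with the same sign, in the following situation:

**(M)** The rays $\phi_n\to\phi$ have contacts $x_n,y_n$, and the rays $\phi_n'\to\phi'$ have contacts $x_n',y_n'$, where $x_n,x_n'\to x$ and $y_n,y_n'\to y\ne x$. Each $\phi_n'$ lies ahead of $(\phi_n;x_n,y_n)$. Finally $e_n\to e(g,m)$ and $e_n'\to e(g,m')$, where $g$ has ends $x,y$ and the distinct points $y,m,m',x$ occur in this order.

Two remarks about (M) will be useful.

- If $\phi'\neq\phi$, then $\phi'$ lies ahead of $(\phi;x,y)$. Indeed it is not on the limiting crosscut, and winding numbers pass to the limit.
- In an affine normalization, any limit $\delta$ of $(\phi'_n-\phi_n)/\|\phi'_n-\phi_n\|$ kills $w_x$ and $w_y$. Indeed $\phi_n'-\phi_n$ is nonnegative on $w_{x_n},w_{y_n}$ and nonpositive on $w_{x'_n},w_{y'_n}$.

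**Proposition 3.1.** *If a contact disc has a monotone test family, then exactly one $\phi\in\mathcal D$ has every point of $S^1$ as a contact.*

*Proof.* Let $H(\phi)$ be the convex hull of the contacts of $\phi$ in the closed Klein disc.

These hulls cover $\mathbb H^2$. To see this, identify $\overline{\mathcal D}$ with the Klein disc so that $\phi_t=t$, and let $r$ be the radial retraction of the plane onto it. For $m\in\mathbb H^2$, Kakutani's theorem gives a point $u$ with $u\in r(u)-H(r(u))+m$. If $|u|\ge1$ this says $u=m$, which is absurd. So $m\in H(u)$.

Call the boundary geodesics of the hulls *edges*; a hull that is a geodesic counts as an edge. If there are no edges, some hull is the whole disc, and uniqueness follows from (∗). Suppose that there is an edge.

By (∗), edges do not cross. So they are leaves of an invariant maximal geodesic lamination $\lambda$. It is nowhere dense, and its complementary regions are ideal triangles [CB]. Each triangle $T$ meets a hull and misses the edges, so it lies in that hull. Since $\Gamma$ permutes the triangles freely, we can choose covectors $\phi_T$ equivariantly with $T\subset H(\phi_T)$.

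Choose finitely many disjoint compact geodesic arcs in $S$, transverse to $\lambda$ and with endpoints off $\lambda$, which together meet every leaf. By compactness, the leaf segments between consecutive intersections have lengths in some interval $[1/L,L]$. Given $\varepsilon>0$, delete subarcs disjoint from $\lambda$ so that all remaining arcs meet $\lambda$ and have length less than $\varepsilon$. This does not change $L$. For each lifted arc $I$ choose, equivariantly, a nonzero vector $e_I\in e(g,m)$, where $g$ is a leaf meeting $I$ at $m$.

The leaf segments fall into finitely many bands of parallel segments. Lift a band $R$ and orient it from an arc $I$ to an arc $I'$. Let $T$ and $T'$ be the triangles bordering it on the right and on the left, and set
$$\beta_R=\log\left|\frac{\phi_{T'}(e_{I'})}{\phi_T(e_{I'})}\right|+\log\left|\frac{\phi_T(e_I)}{\phi_{T'}(e_I)}\right|.$$
For small $\varepsilon$ all four evaluations are nonzero, by compactness. The number $\beta_R$ does not depend on the lift or the orientation.

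Each end of $R$ contributes the logarithm of "left over right", as seen on arrival at that end. The contributions on one side of an arc telescope, and cancel those on the other side. Hence
$$\sum_R\beta_R=0.$$

If $\phi_T$ and $\phi_{T'}$ span the same ray, then $\beta_R=0$. Otherwise, let $x,y$ be the forward and backward ends of the leaf of $R$ bordering $T$. By (∗), $\phi_{T'}$ lies ahead of $(\phi_T;x,y)$. Any sequence of such bands with $\varepsilon\to0$ is in situation (M), after translating by $\Gamma$ and extracting a subsequence. So for small $\varepsilon$ all these $\beta_R$ are nonzero and have the same sign. Since the sum is zero, there are no such bands.

Now take a band through which an edge of some $H(\phi_0)$ runs. The common ray of $\phi_T$ and $\phi_{T'}$ has contacts strictly on both sides of this edge. By (∗) it equals $\phi_0$. This contradicts the definition of an edge. ∎

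## 4. Three types of circle

Write $S^1=\mathbb R/2\pi\mathbb Z$, and let $X_t$, $t\in\mathbb R$, be continuous generators of $\Lambda^2\xi^2(t)$. The wedge pairing $\langle\,,\rangle$ on $\Lambda^2V$ is symmetric, of signature $(3,3)$. Choose the volume form so that $\langle X_t,X_s\rangle>0$ for $t<s<t+2\pi$. Comparing $(t,s)$ with $(s,t+2\pi)$ shows that $X_t$ can be taken periodic. We may assume that the rays $X_t$ are equivariant.

Let $\mathcal N$ be the space of null rays in $\Lambda^2V$, that is, of oriented projective lines. Put
$$\mathcal L=\{\ell\in\mathcal N:\langle\ell,X_t\rangle>0\text{ for all }t\}.$$

**Lemma 4.1.** *A hyperplane $\Pi\subset V$ containing no $\xi^2(t)$ contains an element of $\mathcal L$. The set $\mathcal L$ is nonempty and has at most two components.*

*Proof.* A convex combination of the $X_t$ is null only if it involves a single $t$. So their convex hull misses the maximal isotropic subspace $\Lambda^2\Pi$. A separating functional lies in $(\Lambda^2\Pi)^\perp=\Lambda^2\Pi$. Thus the elements of $\mathcal L$ in $\Pi$ form a nonempty open convex set.

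The oriented hyperplanes containing some $\xi^2(t)$ form an embedded torus in $S^3$, whose complement has two components. So the space of pairs $(\ell,\Pi)$ with $\ell\in\mathcal L$ and $\ell\subset\Pi$ has two components. It maps onto $\mathcal L$. ∎

### Adapted bases

For a geodesic $g$ with ends $x,y$, put $L_i=\xi^i(x)\cap\xi^{5-i}(y)$. Choose a continuous equivariant family of norms on $V$ indexed by $\mathbb H^2$. On each $L_i$, replace the norm at $m\in g$ by its geometric mean over a segment of $g$ of large fixed length centred at $m$.

Let $l_i=l_i(m)\in L_i$ be unit vectors such that $l_1\wedge l_2$ and $l_4\wedge l_3$ are positive multiples of $X_x$ and $X_y$. Exchanging $x$ and $y$ reverses their order. By (F3), if $m'$ lies between $m$ and $x$, then
$$l_i(m')=\mu_il_i(m),\qquad\mu_1>\mu_2>\mu_3>\mu_4>0.\tag{4.1}$$

### Coordinates

Choose an element of $\mathcal L$ and call it $\infty$. Identify $V$ with $\mathbb C\oplus\mathbb C$ so that $\infty$ is the second factor. Lines disjoint from $\infty$ are graphs of maps
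$$N_\ell(\eta)=z\eta+a\bar\eta,\qquad\ell=(z,a)\in\mathbb C^2.$$
We orient them by $\langle\ell,\infty\rangle>0$. Write $X_t=(z_t,a_t)$ and $N_t=N_{X_t}$. Orient the two factors so that the projection $\xi^2(t)\to\mathbb C$ preserves orientation and so that, with a suitable normalization,
$$\langle\ell,\ell'\rangle=\det(N_\ell-N_{\ell'})=|z-z'|^2-|a-a'|^2.$$
Then $|a_s-a_t|<|z_s-z_t|$ for distinct points $s,t$ of $S^1$. So $z_t$ is a Jordan curve, bounding a domain $D$. Orient $S^1$ so that it runs counterclockwise.

Let $\psi_t(z)$ be a continuous argument of $z_t-z$ on the simply connected set $\{(t,z)\in\mathbb R\times\overline D:z\ne z_t\}$. Then $\psi_{t+2\pi}=\psi_t+2\pi$. The difference $\psi_s(z_t)-\psi_t(z_s)$ is constant on $t<s<t+2\pi$. Comparing $(t,s)$ with $(s,t+2\pi)$ gives
$$\psi_s(z_t)=\psi_t(z_s)+\pi.\tag{4.2}$$

For $\ell=(z,a)\neq X_s$ with $z\in\overline D$ and $\langle\ell,X_s\rangle\ge0$, put
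$$M^\ell_s(p)=p+\psi_s(z)+\operatorname{Arg}\Big(1+\frac{a_s-a}{z_s-z}e^{-2ip}\Big).$$
This is an argument of $(N_s-N_\ell)e^{ip}$. It is defined where that vector is nonzero, and it is nondecreasing in $p$.

For $t<s<t+2\pi$ write $M_{ts}=M_s^{X_t}$. This is an increasing diffeomorphism of $\mathbb R$ commuting with translation by $\pi$. By (4.2), $M_{s,t+2\pi}=M_{ts}+\pi$.

Say that the point of $\mathbb P(\xi^2(t))$ spanned by $(e^{ip},N_te^{ip})$ has *angle* $p$, and that the hyperplane $\xi^2(s)+\mathbb R(0,e^{iq})$ has *angle* $q$. They are incident exactly when $M_{ts}(p)\equiv q\pmod\pi$.

Let $P_t$ and $Q_t$ be continuous angles of $\xi^1(t)$ and $\xi^3(t)$. By transversality we may normalize them so that
$$M_{ts}(P_t)<Q_s<M_{ts}(P_t)+\pi\qquad(t<s<t+2\pi).\tag{4.3}$$
Define $k\in\mathbb Z$ by $P_{t+2\pi}=P_t+k\pi$. Then $Q_{t+2\pi}=Q_t+(k+2)\pi$. Applying (4.3) to $(s,t+2\pi)$ gives
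$$M_{ts}(P_s)<Q_t+(k+1)\pi<M_{ts}(P_s)+\pi.\tag{4.4}$$

**Lemma 4.2.** *Either $\xi$ is positive, or $k$ is even, or $k=-1$.*

*Proof.* Take $t_1<t_2<t_3<t_1+2\pi$ and abbreviate $t_i$ to $i$. Put $A=M_{12}$, $B=M_{23}$, $C=M_{13}$. By (4.3) and (4.4), each of the following numbers exceeds the preceding one by an amount in $(0,\pi)$:
$$\begin{gathered}P_1,\quad A^{-1}Q_2,\quad A^{-1}BP_3-k\pi,\quad A^{-1}BC^{-1}Q_1+\pi,\\ A^{-1}BC^{-1}AP_2+(1-k)\pi,\quad A^{-1}BC^{-1}AB^{-1}Q_3+(1-k)\pi,\\ A^{-1}BC^{-1}AB^{-1}CP_1+(2-k)\pi.\end{gathered}$$
The linear map underlying $C$ is the sum of those underlying $A$ and $B$, so $A^{-1}BC^{-1}AB^{-1}C$ covers the identity. Deforming the $a_{t_i}$ linearly to $0$ shows that it is the identity. Hence $0<2-k<6$.

It remains to treat $k=1$ and $k=-3$. The common transversals of the three lines $\xi^2(t_i)$ form a circle. Each point $\xi^1(t_i)$ and each plane $\xi^3(t_i)$ is incident to one transversal. The first six numbers above are the angles at which these six transversals meet $\xi^2(t_1)$. For $k=1$ or $k=-3$ they are distinct modulo $\pi$ and cyclically ordered, in one direction or the other.

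The group $\mathrm{PGL}_4(\mathbb R)$ is transitive on triples of skew lines, and the stabilizer acts on the transversals as $\mathrm{PGL}_2(\mathbb R)$. So the triples of flags with this ordering form a connected family of transverse triples modulo $\mathrm{PGL}_4(\mathbb R)$.

The rational normal curve $(e^{it/2},e^{3it/2})$ has $z_t=2e^{it}$, $a_t=-e^{2it}$ and $P_t=t/2$, hence $k=1$. So this family contains a positive triple, and (F1) applies. ∎

## 5. The integer $k$ is not even

Suppose that $k$ is even. Then there are periodic generators $v_t$ of $\xi^1(t)$ and periodic covectors $f_t$ with kernel $\xi^3(t)$. We may assume that $f_s(v_t)>0$ for $s\neq t$ and that these rays are equivariant.

By (F2) the $v_t$ span $V$. So the cone $\{\phi:\phi(v_t)\ge0\text{ for all }t\}$ has a compact convex slice $C$, which has an interior point $\phi_*$ proportional to $f_0+f_\pi$. We normalize covectors to lie in this slice. The $f_t$ form a Jordan curve in the sphere $\partial C$. Let $\mathcal D$ be one complementary component, which we may assume invariant. With $\phi_t=f_t$ and $w_t=v_t$, it is a contact disc.

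In the adapted bases, take $l_1$ and $l_4$ to be positive multiples of $v_x$ and $v_y$.

**Lemma 5.1.** *If $\phi\in C$ kills $v_x$ and $v_y$, where $x\ne y$, then $\phi(l_2)\phi(l_3)\ge0$.*

*Proof.* Suppose the product is negative. Let $\ell\subset\ker\phi$ be an oriented line pairing positively with $X_x$ and $X_y$. Then $\ell\wedge v_x$ and $\ell\wedge v_y$ are opposite orientations of $\ker\phi$. So $\ell$ contains a positive combination $o$ of $v_x$ and $v_y$, and $f_t(o)>0$ for every $t$.

It follows that $\ker\phi$ contains no $\xi^2(t)$. Indeed, such a $t$ would differ from $x$ and $y$, and taking $\ell=X_t$ would give $f_t(o)=0$.

By Lemma 4.1 we may therefore take $\ell\in\mathcal L$. Use this line as $\infty$ in §4, and let $k'$ be the resulting integer. Since $\phi(v_t)\ge0$, the vector $e^{iP_t}$ stays in a closed half-plane, so $k'=0$. Since $f_t(o)\neq0$, the vector $e^{iQ_t}$ avoids a line, so $k'+2=0$. This is a contradiction. ∎

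Thus $e(g,m)=\mathbb R(l_2+l_3)$ is a test family. We show that it is monotone.

In situation (M), pass to a subsequence along which the direction of $\phi_n'-\phi_n$ converges to $\delta$. Project $\partial C$ radially from $\phi_*$ to a round sphere, oriented so that $f_t$ runs counterclockwise around $\mathcal D$. At $\phi$, the direction $\delta$ lies in the closed sector running counterclockwise from $f_x-\phi$ to $f_y-\phi$. If $\phi'=\phi$, this follows by passing to the limit. If $\phi'\ne\phi$, the segment $(\phi,\phi']$ misses the crosscut and $\partial\mathcal D$, so all of it lies ahead.

Since $\delta$ kills $v_x$ and $v_y$, evaluation on these vectors gives
$$\phi_*-\phi=c_1(f_x-\phi)+c_2(f_y-\phi)+c_3\delta,\qquad c_1,c_2>0.$$
After projection, the line $\mathbb R\delta$ therefore strictly separates $f_x-\phi$ from $f_y-\phi$. So $(f_x-\phi,\delta)$ projects to a positive basis. Consequently $\phi\wedge f_y\wedge f_x\wedge\delta$ has a sign that does not depend on the data in (M). Evaluating on the positive basis $(l_1,l_2,l_4,l_3)$ shows that the same holds for the nonzero number
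$$J=\phi(l_2)\delta(l_3)-\phi(l_3)\delta(l_2).$$

Put $e=l_2+l_3$ and $e'=\mu_2l_2+\mu_3l_3$. The derivative of $\log|\phi(e')/\phi(e)|$ in the direction $\delta$ is
$$\frac{(\mu_3-\mu_2)J}{\phi(e)\phi(e')}.$$
By (4.1) and Lemma 5.1 it is nonzero and has a fixed sign. This proves monotonicity when $\phi=\phi'$. When $\phi\ne\phi'$, integrate along $[\phi,\phi']$, on which $J$ is constant.

Proposition 3.1 now gives a nonzero covector killing all the $v_t$. This contradicts (F2).

## 6. The integer $k$ is not $-1$

Suppose that $k=-1$. We construct a contact disc of lines, with $W=W^*=\Lambda^2V$ and $\phi_t=w_t=X_t$. Call $\ell,\ell'\in\mathcal N$ *compatible* if $\langle\ell,\ell'\rangle\ge0$.

### 6.1. Directions

A *direction at $t$* is a null ray in $X_t^\perp/X_t$. In the chart it is a half-line
$$\ell=(z_t-re^{i\psi},\,a_t+re^{i\theta}),\qquad r>0.$$
Put $p=(\theta-\psi)/2$ and $q=(\theta+\psi+\pi)/2$. Then
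$$(N_t-N_\ell)e^{i\alpha}=2r\sin(\alpha-p)\,e^{iq}.\tag{6.1}$$
So $\ell$ meets $\xi^2(t)$ in the point of angle $p$, and spans with it the hyperplane of angle $q$. Two points on null half-lines with a common origin satisfy
$$\langle\ell,\ell'\rangle=2rr'(\cos\Delta\theta-\cos\Delta\psi)=-4rr'\sin\Delta p\,\sin\Delta q,\tag{6.2}$$
where $\Delta$ denotes the difference of coordinates.

A *lifted direction* has $\theta\in\mathbb R$ and $\psi\in\mathbb R/2\pi\mathbb Z$. Equivalently, it is a pair $(p,q)$ modulo $\mathbb Z(-\pi,\pi)$. Because $k=-1$, the lifted direction
$$o_t=(P_t,Q_t)$$
depends only on $t\in S^1$. A lifted direction at $t$ is **good** if its difference from $o_t$ satisfies $|\Delta\theta|\le\operatorname{dist}(\Delta\psi,2\pi\mathbb Z)$. Equivalently,
$$p-P_t\ \text{ and }\ Q_t-q\ \text{ lie in a common interval }[j\pi,(j+1)\pi],\quad j\in\mathbb Z.\tag{6.3}$$

Let $x<y<x+2\pi$ and $M=M_{xy}$. The null rays $\ell$ in $X_x^\perp\cap X_y^\perp$ identify directions at $x$ with directions at $y$. This identification is lifted by
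$$\Phi_{xy}(p,q)=(M^{-1}q,Mp).$$
Indeed, for $\ell$ in the chart, (6.1) gives
$$(N_y-N_x)e^{ip_x}=2r_y\sin(p_x-p_y)e^{iq_y},\qquad(N_y-N_x)e^{ip_y}=2r_x\sin(p_x-p_y)e^{iq_x},$$
and we may choose representatives making the sine positive. The other $\ell$ follow by changing sign and by continuity.

We need two properties of $\Phi_{xy}$.

- It changes $\theta$ by less than $\pi$, because $|M(p)-p-\psi_y(z_x)|<\pi/2$.
- By (4.3) and (4.4), $\Phi_{xy}(o_x)$ and $\Phi_{xy}^{-1}(o_y)$ are good, with strict inequalities. Each is therefore the only good lift of its direction.

### 6.2. Sections

There is a continuous map $a_*:\mathbb C\to\mathbb C$ with
$$|a_*(z)-a_t|<|z-z_t|\quad\text{whenever }z\ne z_t.$$
This is Kirszbraun's argument. For $z$ off the curve, let $a$ minimize $\mu=\max_t|a-a_t|/|z-z_t|$. Then $\sum c_i(a-a_{t_i})=0$ for some distinct maximizing $t_i$ and some $c_i>0$. If $\mu\ge1$ there are at least two terms, and
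$$(a-a_{t_i})\cdot(a-a_{t_j})\ge\mu^2(z-z_{t_i})\cdot(z-z_{t_j}),$$
strictly for $i\neq j$. Summing gives $0>|\sum c_i(z-z_{t_i})|^2$. So $\mu<1$. Now use a partition of unity off the curve, and set $a_*(z_t)=a_t$.

Let $A\subset S^1$ be either finite or all of $S^1$. Put $U=\mathbb C\setminus\{z_t:t\in A\}$ in the first case, and $U=D$ in the second. For $z\in U$, the convex body
$$K^A_z=\{a:|a-a_t|\le|z-z_t|\text{ for all }t\in A\}$$
contains $a_*(z)$ in its interior. Given a continuous $\tau:U\to\mathbb R$, let $F_\tau(z)$ be the point of $\partial K_z^A$ in direction $e^{i\tau(z)}$ from $a_*(z)$. We call $\tau$ an **$A$-section** if $F_\tau$ is $1$-Lipschitz. We extend $F_\tau$ by $F_\tau(z_t)=a_t$ for $t\in A$.

Each point $\ell=(z,F_\tau(z))$ with $z\in U$ has a contact $t\in A$, meaning $\langle\ell,X_t\rangle=0$. Its direction at $t$ has a unique lift with $|\theta-\tau(z)|<\pi/2$, since $e^{i\theta}$ is an outward normal of $K_z^A$. The lifts at different contacts correspond under the maps $\Phi_{xy}$. The section is **good** if all these lifted directions are good.

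Sections have two elementary properties.

**(S1)** The graph contains the segment $[\ell,X_t]$, and the lifted direction is constant along it.

Indeed, the projected segment meets no other $z_s$ with $s\in A$. Otherwise compatibility would put $X_s$ on $[\ell,X_t]$, contradicting $\langle X_s,X_t\rangle>0$. Moreover a $1$-Lipschitz map that preserves the distance between the ends of a segment is affine on it.

**(S2)** The maximum and the minimum of two $A$-sections are $A$-sections.

Indeed, suppose different sections are selected at $z$ and $z'$. Then $[z,z']$ contains either a point where the sections agree or a point $z_t$ with $t\in A$. Apply the triangle inequality through that point.

**Lemma 6.1.** *For finite $A$ and distinct $x,y\in A$, there is an $A$-section in which both $o_x$ and $o_y$ occur.*

*Proof.* Use linear coordinates $(h,z,a,h')$ on $\Lambda^2V$ in which $h=\langle\cdot,\infty\rangle$, the chart is $(1,z,a,|z|^2-|a|^2)$, and $\infty=(0,0,0,1)$.

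Diagonalizing the pairing identifies $\mathcal N$ with $S^2\times S^2$, so that pairwise compatible sets are the graphs of $1$-Lipschitz maps on subsets of the first factor. Call such a set a *sheet* if it projects onto the first factor. A sheet is a topological sphere.

A *marked sheet* is a sheet $\Sigma$ with the following data.

- A finite set of *vertices* in $\Sigma$, chosen among $\infty$ and the $X_t$. Every point of $\Sigma$ must be orthogonal to some vertex.
- A continuous real function $\theta(X,\ell)$, defined for vertices $X$ and $\ell\in\Sigma\cap X^\perp\setminus\{X\}$. It must be an argument of $a-ha_t$ when $X=X_t$, and of $a$ when $X=\infty$. We require $|\theta(X,\ell)-\theta(X',\ell)|<\pi$ whenever both are defined.

For $X=X_t$, this function lifts the direction of $\ell$ at $t$.

*The initial sheet.* Since $\Phi_{xy}^{-1}(o_y)$ is good, there is a $1$-Lipschitz function $\psi\mapsto\theta$, from $\mathbb R/2\pi\mathbb Z$ to $\mathbb R$, whose graph contains $o_x$ and $\Phi_{xy}^{-1}(o_y)$. By (6.2) it defines a circle of pairwise compatible rays in $X_x^\perp\cap X_y^\perp$. Join each of them to $X_x$ and to $X_y$ by segments. The result is a pairwise compatible sphere, hence a sheet. Mark it at $X_x$ by the chosen function, and at $X_y$ by its image under $\Phi_{xy}$. Both $o_x$ and $o_y$ occur.

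*Inserting a vertex.* We insert first $\infty$, and then the remaining $X_t$ with $t\in A$. A new vertex $X$ pairs positively with all old ones, so $\pm X\notin\Sigma$. Put
$$\Sigma'=\{\ell\in\Sigma:\langle\ell,X\rangle\ge0\}\ \cup\bigcup_{\ell\in\Sigma\cap X^\perp}[X,\ell].$$
This set is pairwise compatible.

It is also a sheet. Let $\sigma$ be the projection of $X$ to the first sphere. The function $\langle\cdot,X\rangle$ on $\Sigma$ is positive over $-\sigma$, because $-X\notin\Sigma$. If it is negative over some point, it therefore vanishes further along the meridian from $\sigma$ through that point. The corresponding segment $[X,\ell]$ covers the point.

Points of $[X,\ell)$ pair positively with every old vertex. So they are not in $\Sigma$, and distinct new segments meet only at $X$.

At $\ell\in\Sigma\cap X^\perp$, the angles from $X$ and from the old vertices orthogonal to $\ell$ lie in an open half-circle. Indeed, they all coincide if $h=0$, and they are within $\pi/2$ of $\arg(a-a_*(z))$ if $h>0$. The case $h<0$ does not occur, because $\infty$ is inserted first. So the new angle has a unique lift within $\pi$ of the old lifts. It varies continuously, and we extend it as a constant along $(X,\ell]$. This marks $\Sigma'$ without changing anything near the old vertices.

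*Conclusion.* In the final sheet, the part $h>0$ is a nonempty open subset of a sphere and a closed $1$-Lipschitz graph in the chart. By invariance of domain it is the graph of a map $F$ defined on all of $\mathbb C$. We have $F(z)\in\partial K_z^A$ on $U$. Let $\tau$ be the lift of $\arg(F-a_*)$ within $\pi/2$ of the marking. This is the required section. ∎

**Proposition 6.2.** *There is a good $S^1$-section whose graph is invariant under a finite-index subgroup of $\Gamma$.*

*Proof.* *Finite sets.* For finite $A$, let $\tau_{xy}=\tau_{yx}$ be given by Lemma 6.1. By (S2),
$$\tau=\max_{x\in A}\ \min_{y\in A\setminus\{x\}}\tau_{xy}$$
is an $A$-section.

Fix $t\in A$ and a point $z$ close to $z_t$ on the half-line given by $o_t$. All the $\tau_{ty}(z)$ have the same value. The term $x=t$ of the maximum equals this value, and every other term is at most this value. So $o_t$ occurs in $\tau$.

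Near $z_t$ the only contact is $t$. By (S1) and (6.2), the lifted directions at $t$ form the graph of a $1$-Lipschitz function $\psi\mapsto\theta$. This graph contains $o_t$, so $\tau$ is good.

*Passing to the limit.* Take increasing finite sets with dense union. Their good sections are uniformly bounded. They are equicontinuous on compact subsets of $D$, where $|F_\tau-a_*|$ is bounded below. A subsequence converges on $D$ to an $S^1$-section in which every point has at least one good lifted direction. If $t$ is any contact of a point $\ell$, interior points of $[\ell,X_t]$ have no other contact. So by (S1) the limit is good.

The same argument shows that the set of good $S^1$-sections is compact. It is closed under finite maxima, so it has a greatest element.

*Invariance.* The set $\{(z,a)\in\mathcal L:z\in D\}$ is a component of $\mathcal L$. By Lemma 4.1 we may assume that $\Gamma$ preserves it. Then $\Gamma$ preserves
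$$Y=\{(z,a):z\in D,\ a\in\partial K^{S^1}_z\}.$$
The universal cover of $Y$ is $D\times\mathbb R$, with coordinates $(z,\tau)$. A point of it is a line in $Y$ together with lifts of its directions at all contacts, corresponding under the maps $\Phi_{xy}$.

After passing to a subgroup of index at most two, $\Gamma$ preserves the field of directions underlying $o_t$. Lift its action on directions by requiring $\gamma o_t=o_{\gamma t}$. In the coordinates $(p,q)$ it then acts by pairs of increasing homeomorphisms commuting with translation by $\pi$. So it preserves goodness, by (6.3). It commutes with the maps $\Phi_{xy}$, since these are the only lifts for which $\Phi_{xy}(o_x)$ is good. We obtain a continuous action on $D\times\mathbb R$ commuting with $\tau\mapsto\tau+2\pi$.

The image under $\gamma$ of the closed graph of $F_\tau$ is a pairwise compatible disc bounded by the curve $X_t$, with interior in $Y$. It projects injectively into $\overline D$, and hence onto $\overline D$. So $\Gamma$ permutes the good sections.

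It also preserves their order, since the region above a section $\tau$ is the complementary component containing $\tau+2\pi$. Therefore it fixes the greatest good section. ∎

By (S1), the closed graph of this section is a contact disc $\overline{\mathcal D}$. Its points are pairwise compatible.

### 6.3. The position of the contact points

For $\ell=(z,a)\in\mathcal D$ and a contact $t\in\mathbb R$, use $\psi=\psi_t(z)$ and the lifted $\theta$ to define real numbers $p_t,q_t$.

**Lemma 6.3.** *Let $\ell\in\mathcal D$ have contacts $x<y<x+2\pi$, and put $M=M_{xy}$. Then $0<\psi_y(z)-\psi_x(z)<2\pi$, and*
$$q_y=Mp_x,\qquad q_x=Mp_y,\qquad P_x\le p_x\le M^{-1}Q_y,\qquad P_y\le p_y\le M^{-1}Q_x.$$

*Proof.* Follow $\psi_y$ along $[z,z_x]$ and $\psi_x$ along $[z,z_y]$. By (4.2), $\psi_y(z)-\psi_x(z)$ equals $\pi$ plus or minus the sum of the angles at $z_x$ and $z_y$ of the triangle $zz_xz_y$. So it lies in $(0,2\pi)$.

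As in (6.2), $\langle X_x,X_y\rangle>0$ gives $\cos(\theta_y-\theta_x)>\cos(\psi_y(z)-\psi_x(z))$. Since $|\theta_y-\theta_x|<\pi$, it follows that $0<p_x-p_y<\pi$.

Slide $\ell$ along $[\ell,X_x]$. By (6.1) the vector $(N_s-N_\ell)e^{ip_x}$ does not change, so
$$M_s^\ell(p_x)=M_{xs}(p_x)\qquad(x<s<x+2\pi).$$
For $s=y$, this number is congruent to $q_y$ modulo $2\pi$ by (6.1). Both are within $\pi/2$ of $p_x+\psi_y(z)$, so $q_y=Mp_x$. The same argument for $(y,x+2\pi)$ gives $q_x=Mp_y$.

For $y<s<x+2\pi$ we have
$$M_{ys}(p_y)=M^\ell_s(p_y)\le M_s^\ell(p_x)=M_{xs}(p_x).$$
If $p_x\le P_x$, the right side is less than $Q_s$ by (4.3). Letting $s\to x+2\pi$ gives $q_x+\pi\le Q_x+\pi$. Thus
$$p_x\le P_x\ \Longrightarrow\ q_x\le Q_x.$$

Now replace $a$ by $\bar a$ and $\theta$ by $-\theta$ throughout. This replaces $(p,q)$ by $(\frac\pi2-q,\frac\pi2-p)$, and $M_{ts}$ by $\alpha\mapsto\frac\pi2-M_{ts}^{-1}(\frac\pi2-\alpha)$. Making the same substitution in $(P,Q)$ exchanges (4.3) and (4.4). The preceding argument therefore also gives
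$$q_x\ge Q_x\ \Longrightarrow\ p_x\ge P_x.$$

If one of $p_x-P_x$ and $Q_x-q_x$ were negative, both would be nonpositive by (6.3). The two implications would then make both nonnegative, a contradiction. So $p_x\ge P_x$ and $q_x\le Q_x$. The same holds at $y$, and the lemma follows. ∎

### 6.4. Monotonicity

The angles $P_x$ and $M^{-1}Q_y$ are those of $L_1$ and $L_2$. The angles $P_y$ and $M^{-1}Q_x$ are those of $L_4$ and $L_3$. In each pair the difference lies in $(0,\pi)$. So Lemma 6.3 says that
$$\ell=\pm(\alpha_1l_1+\alpha_2l_2)\wedge(\alpha_4l_4+\alpha_3l_3),\qquad\alpha_i\ge0.$$
Hence $e(g,m)=\mathbb R\,(l_1-l_2)\wedge(l_4-l_3)$ is a test family. With the notation of (4.1),
$$\left|\frac{\langle\ell,e(g,m')\rangle}{\langle\ell,e(g,m)\rangle}\right|=\text{const}\cdot\frac{\alpha_1/\mu_1+\alpha_2/\mu_2}{\alpha_1+\alpha_2}\cdot\frac{\alpha_4/\mu_4+\alpha_3/\mu_3}{\alpha_4+\alpha_3}.\tag{6.4}$$
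This has positive derivative in $p_x$ and negative derivative in $p_y$.

Consider situation (M), with $\ell_n\to\ell=(z,a)$ and $\ell_n'\to\ell'=(z',a')$. We show that $\beta$ is eventually positive.

*Case $\ell\ne\ell'$.* Since $\ell'$ lies ahead, the two crosscuts bound a simple counterclockwise quadrilateral $z_x,z',z_y,z$ in $\overline D$. Its interior angle at $z_x$ is $\psi_x(z)-\psi_x(z')>0$. So in passing from $\ell$ to $\ell'$ we have $\Delta q_x<\Delta p_x$.

Both differences are less than $\pi$ in absolute value, by Lemma 6.3. Compatibility and (6.2) then give $\Delta p_x\ge0\ge\Delta q_x$. Thus $\Delta p_x\ge0\ge\Delta p_y$, and they are not both zero. By (6.4), $\beta$ has a positive limit.

*Case $\ell=\ell'$.* Let $\delta=(\dot z,\dot a)$ be a limiting direction of $\ell_n'-\ell_n$ in the chart. It is tangent to the surface of lines meeting $\xi^2(x)$ and $\xi^2(y)$, on which $(p_x,p_y)$ are coordinates. Compatibility gives $|\dot a|\le|\dot z|$. So $\dot z\ne0$ and $\dot p_x\dot q_x\le0$, that is, $\dot p_x\dot p_y\le0$. Since $\ell_n'$ lies ahead, $\dot z$ has an argument $\alpha\in[\psi_x(z),\psi_y(z)]$.

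Suppose that $\dot p_x\le0\le\dot p_y$. Then $\dot\psi_x=\dot q_x-\dot p_x>0$ and $\dot\psi_y=\dot q_y-\dot p_y<0$. But
$$\dot\psi_t=-\frac{|\dot z|\sin(\alpha-\psi_t)}{|z_t-z|}.$$
So $\alpha-\psi_x>\pi$ and $\psi_y-\alpha>\pi$, contradicting $\psi_y-\psi_x<2\pi$.

Hence $\dot p_x\ge0\ge\dot p_y$, and they are not both zero. By (6.4), $\beta/\|\ell'_n-\ell_n\|$ has a positive limit along the subsequence.

The test family is therefore monotone. By Proposition 3.1, exactly one line of $\mathcal D$ meets every $\xi^2(t)$. This line is $\Gamma$-invariant, contradicting (F2).

So $k\ne-1$. With §5 and Lemma 4.2, this proves Theorem A. ∎

## 7. Proof of Theorem C

Let $\mathbf V$ be the flat rank-two bundle of a lift to $\mathrm{SL}_2(\mathbb R)$ of the Fuchsian representation of $S$. We deform $\mathbf E=(\mathbf V\otimes\mathbf V)\oplus\mathbf V$ and then add an undeformed summand. The deformation depends on a parameter $\kappa>0$. The tensor product of [YZ] corresponds to $\kappa=1$, whereas we need $\kappa$ small.

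### The deformation

Identify $\mathbf V$ with a square root $K^{1/2}$ of the canonical bundle, with complex structure $J$. Its flat connection is $\nabla=\nabla^0+\Psi$, where $\nabla^0$ is the unitary spin connection. In a unitary frame whose square is the unit coframe $\omega$,
$$\Psi\eta=\tfrac12\bar\omega\,\bar\eta,\qquad\Psi\wedge\Psi=\tfrac12J\,\mathrm{vol}.$$

Let $u=f\omega$ be a nonzero holomorphic $K^{1/2}$-valued $1$-form; one exists by Riemann–Roch. Then $d^{\nabla^0}u=0$ and $\Psi\wedge u=0$. So $u$ and its real transpose $u^\top$ are both $\nabla$-closed, and
$$u^\top\wedge u=0,\qquad u\wedge u^\top=-|f|^2J\,\mathrm{vol}.$$
The class of $u$ is nonzero, since its cup square under the determinant pairing is $2\int|f|^2$.

Solve $\varphi-\frac12\Delta\varphi=|f|^2$, where $\Delta=\operatorname{div}\operatorname{grad}$. By the strong maximum principle, $\varphi>0$. Put $b=\varphi\Psi-\frac12(*d\varphi)J$. Since $d\varphi-i*d\varphi$ has type $(0,1)$,
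$$d^\nabla b=(d\varphi-J*d\varphi)\wedge\Psi+(\varphi-\tfrac12\Delta\varphi)J\,\mathrm{vol}=-u\wedge u^\top.$$

Let $T$ act on $\mathbf V\otimes\mathbf V$ by $\kappa$ on $\mathrm{Sym}^2\mathbf V$ and by $1$ on $\Lambda^2\mathbf V$. Then $T^2=\frac{1+\kappa^2}2-\frac{1-\kappa^2}2\mathsf s$, where $\mathsf s$ swaps the factors. Put $U=u\otimes1$ and
$$A_1=\begin{pmatrix}0&TU\\U^\top T&0\end{pmatrix},\qquad A_2=\begin{pmatrix}T(b\otimes1)T&0\\0&\frac{1-\kappa^2}2\,b\end{pmatrix}.$$
Both are traceless. Using $U^\top\wedge U=0$ and $U^\top\mathsf s\wedge U=-u\wedge u^\top$, we get
$$d^\nabla A_1=0,\qquad d^\nabla A_2+A_1\wedge A_1=0.$$

Let $\mathsf a$ range over a finite-dimensional space of closed block-off-diagonal forms that contains $A_1$ and spans their cohomology. Let $\mathsf b$ range over traceless $1$-forms of Sobolev class $H^3$. The connection $\nabla+\varepsilon\mathsf a+\varepsilon^2\mathsf b$ is flat if
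$$d^\nabla\mathsf b+(\mathsf a+\varepsilon\mathsf b)\wedge(\mathsf a+\varepsilon\mathsf b)=0.\tag{7.1}$$

At $(\varepsilon,\mathsf a,\mathsf b)=(0,A_1,A_2)$, the derivative of the left side in $(\mathsf a,\mathsf b)$ maps onto the traceless $2$-forms of class $H^2$. Indeed, by Hodge theory and Poincaré duality, an annihilator of its image is a parallel traceless endomorphism $Z$ for which $[Z,A_1]$ is exact. By Schur's lemma, $Z$ is scalar on each of $\mathrm{Sym}^2\mathbf V$, $\Lambda^2\mathbf V$ and $\mathbf V$. The components of $A_1$ from $\mathbf V$ to the other two summands are images of $u$ under split injections of flat bundles, so they are not exact. Hence the three scalars agree, and $Z=0$.

The implicit function theorem gives solutions of (7.1) with $(\mathsf a,\mathsf b)\to(A_1,A_2)$ in $C^1$ as $\varepsilon\to0$. Let $\rho_\varepsilon$ be the direct sum of the resulting holonomy with that of $\mathrm{Sym}^{d-7}\mathbf V$, which has rank $d-6$. For $d=6$ omit this summand.

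### Domination

Work on the spin double cover of the unit tangent bundle. There $\mathbf V$ has an orthonormal frame $e_\pm$ of eigenvectors of $\Psi$, with eigenvalues $\pm\frac12$, which is $\nabla^0$-parallel along the geodesic flow. Write $u=f_+e_++f_-e_-$ and $e_{\pm\pm}=e_\pm\otimes e_\pm$. Parallel transport along the reversed flow is
$$\dot y=(H+\varepsilon\mathsf a+\varepsilon^2\mathsf b)\,y.$$
Here $H$ is constant and diagonal. Its entries $h_i$, the *weights*, are:

- $1,0,0,-1$ on $\mathbf V\otimes\mathbf V$;
- $\pm\frac12$ on $\mathbf V$;
- $\pm\frac12,\pm\frac32,\dots,\pm\frac{d-7}2$ on the added summand.

Only the weights $0$ and $\pm\frac12$ can be repeated, and each occurs at most twice.

For $c\neq0$ and a continuous function $F$, let $R_cF$ be the unique continuous solution of $\dot r=cr+F$. Write $\sim$ for equality up to the flow derivative of a continuous function. Put $n_\pm=\frac12(R_{-1/2}f_\pm)^2\ge0$. Differentiating $n_\pm$ and $(R_{1/2}f_\pm)(R_{-1/2}f_\pm)$ gives
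$$f_\pm R_{-1/2}f_\pm\sim n_\pm,\qquad f_\pm R_{1/2}f_\pm\sim-n_\pm.\tag{7.2}$$

The form $\mathsf a$ only connects integer weights with half-integer weights. The change of frame $1+\varepsilon G$, with $G_{ij}=R_{h_i-h_j}\mathsf a_{ij}$, removes the term of order $\varepsilon$. It leaves the second-order term
$$B_{ij}=\mathsf b_{ij}+\sum_l\mathsf a_{il}\,R_{h_l-h_j}\mathsf a_{lj}.$$
Up to $o(1)$ we may evaluate this at $(A_1,A_2)$. A further change of frame $1+\varepsilon^2G'$ removes the entries between distinct weights, and changes the other entries by any flow derivatives we choose.

*Weight $0$.* We have $U^\top e_{+-}=f_+e_-$ and $U^\top e_{-+}=f_-e_+$. By (7.2), the block on $(e_{+-},e_{-+})$ is equivalent to
$$T\begin{pmatrix}\varphi/2+n_+&0\\0&-\varphi/2-n_-\end{pmatrix}T.$$
In the basis $e_{+-}\pm e_{-+}$, both off-diagonal entries equal $\frac\kappa2(\varphi+n_++n_-)>0$.

*Weights $\pm\frac12$.* We have $Ue_+=f_+e_{++}+f_-e_{-+}$ and $Ue_-=f_+e_{+-}+f_-e_{--}$. By (7.2), the diagonal entry at $e_\pm\in\mathbf V$ is equivalent to
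$$\pm\Big(\frac{1-\kappa^2}4\,\varphi+\frac{1+\kappa^2}2\,n_\mp-\kappa^2n_\pm\Big).$$
Fix $\kappa>0$ so small that both brackets are everywhere positive. All entries involving the added summand vanish.

The equation is now $\dot y=(H+\varepsilon^2B+o(\varepsilon^2))y$, uniformly, with $B$ block diagonal by weights. For small $\varepsilon$ the dominated splitting by weights persists. Its summands are graphs of bounded slope over the weight spaces. In graph coordinates, the equation on the summand of weight $h$ has matrix $h+\varepsilon^2(B_h+o(1))$.

For $h=0$, the off-diagonal entries are positive, so the positive quadrant is strictly preserved. For $h=\pm\frac12$ and $d\geq 8$, the matrix $B_h$ is diagonal with everywhere distinct entries, so a cone about the dominant axis is strictly preserved. By the cone criterion, each rank-two summand has a dominated splitting into lines. By (F3), $\rho_\varepsilon$ is Borel Anosov for small $\varepsilon\ne0$.

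Finally, Hitchin representations form a union of components of the representation space, and all are Borel Anosov ([FG], [L]). The limit $\rho_0$ is not Borel Anosov, since the weight $0$ is repeated. So $\rho_\varepsilon$ is not Hitchin for small $\varepsilon$. For $d\ge8$ it is reducible by construction. ∎
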